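\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbC}{\mathbb C}
\newcommand{\Eq}{\mathrel{\mathsf E}}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bL}{\mathbf L}
\newcommand{\bO}{\mathbf O}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\ind}{ind}

\title[Complexity of similarity and equivalence after extension]{The complexity of similarity and of equivalence after extension for operators on a Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

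\keywords{Similarity, equivalence after extension, complete analytic equivalence relation, Hilbert representations of quivers, Kaplansky's test problems}
\subjclass{47A05, 47A65, 47A56, 03E15, 16G20}

\begin{document}

\begin{abstract}
We prove that similarity of bounded operators on a separable Hilbert space is a complete analytic equivalence relation, even for operators whose cube is zero. The same holds for strong equivalence and equivalence after extension of every finite connected diagram of operators other than a single arrow between two spaces. Thus the known spectral classification of one operator is the only Borel case. We also answer Kaplansky's first two test problems for similarity in the negative.
\end{abstract}

\maketitle

\section{Introduction}

Equivalence after extension is used to replace an operator, or an operator function, by a simpler one with the same solvability properties~\cite{GKL,BGK}. Two kinds of questions have been asked about it. The first is how it compares with related notions such as Schur coupling: the two agree on Hilbert spaces~\cite{HR,Ti}, but not on Banach spaces~\cite{HMRR,HL}. The second is how to recognize equivalent objects. For one Hilbert space operator, Timotin~\cite{Ti}, refining work of K\"othe and of Fillmore and Williams~\cite{FW}, gave a complete answer in terms of dimensions of kernels and of spectral subspaces. One would like such an answer for pencils, factorizations and operator functions. This includes the problem of classifying operators up to similarity, since $zI-T$ and $zI-S$ are equivalent after extension on a neighbourhood of the two spectra exactly when $T$ and $S$ are similar~\cite{GKL,KMR}.

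We show that all these problems are as hard as their form allows. Our main result, Theorem~\ref{th:main}, says that \emph{similarity of operators on $\ell^2$ is a complete analytic equivalence relation, and remains so on the operators $N$ with $N^3=0$}. In particular similarity is not Borel, so it cannot be decided by countably many Borel conditions such as those in~\cite{Ti}. It has exactly the complexity of isomorphism of separable Banach spaces, which was determined in~\cite{FLR}. The exponent $3$ is optimal. Theorem~\ref{th:dichotomy} settles the question for every finite connected diagram of operators: strong equivalence and equivalence after extension are Borel for a single arrow between two spaces, and complete analytic in all other cases. The method also produces non-similar operators $N,N'$, each similar to a direct summand of the other, such that $N\oplus N$ is similar to $N'\oplus N'$ (Theorem~\ref{th:kaplansky}).

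Several neighbouring relations are known to be much simpler. Unitary equivalence of operators is Borel~\cite{HT} (see also~\cite{DG}), although it admits no classification by countable structures~\cite{KeS}. Unitary equivalence of dense operator ranges is Borel as well~\cite{AM}. Up to quasisimilarity, nilpotent operators have Jordan models~\cite{ADF}. Kaplansky's test problems~\cite{Ka} have positive answers for unitary equivalence~\cite{KS}. Diagrams of Hilbert space operators up to bounded isomorphism have been studied by Enomoto and Watatani~\cite{EW1,EW2,EW3}, who point out the difficulty of the Dynkin diagrams. To our knowledge, it had not been decided even whether similarity is Borel.

Some of our ingredients have well-known sources. Coding an analytic set by a tree whose branches give direct summands is a standard device in Banach space theory~\cite{Bo,FLR}. There it relies on norms that are far from Hilbertian, and we use a different mechanism: a branch gives an isomorphism that moves one dimension from one place to another, and a conservation law for Fredholm indices recovers branches from an arbitrary isomorphism. The index obstruction attached to matrix units modulo compact operators is familiar from extension theory~\cite{BDF}, and is akin to the one used for the Schr\"oder--Bernstein problem in~\cite{GM}. We also use operator weighted shifts~\cite{La} in the triangular form introduced by Foguel~\cite{Fo}. An algebraic analogue of Section~\ref{se:two} is the wildness of Birkhoff's problem on subgroups of abelian groups~\cite{RS}.

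After the preliminaries, Section~\ref{se:coding} develops the basic tool, which codes an analytic equivalence relation by sequences of operators intertwined up to a bounded error. Section~\ref{se:shifts} turns such a sequence into one operator, and Section~\ref{se:two} turns one operator into a diagram with two arrows. The main theorems are proved in Section~\ref{se:main}, and the test problems are treated in Section~\ref{se:kaplansky}.

\section{Preliminaries}\label{se:prelim}

Hilbert spaces are complex and separable, operators are bounded, and $\bbN=\{0,1,\dots\}$. We write $\LL(X,Y)$ for the space of operators from $X$ to $Y$, and $\LL(X)=\LL(X,X)$. The index of a Fredholm operator is $\ind T=\dim\ker T-\dim\ker T^*$.

A \emph{quiver} $\Gamma$ is a finite directed graph; loops and multiple arrows are allowed. A \emph{representation} $V$ of $\Gamma$ assigns a Hilbert space $X_p$ to each vertex $p$ and an operator $V_a\in\LL(X_p,X_q)$ to each arrow $a:p\to q$. We consider the following relations.

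\begin{itemize}
\item[(S)] Operators $T,S$ are \emph{similar}, written $T\approx S$, if $UT=SU$ for some invertible $U$.
\item[(E)] Representations $V,V'$ are \emph{strongly equivalent} if there are invertible operators $U_p\in\LL(X_p,X'_p)$ with $U_qV_a=V'_aU_p$ for each arrow $a:p\to q$.
\item[(EE)] Representations $V,V'$ are \emph{equivalent after extension} if $(V_a\oplus I_{\ell^2})_a$ and $(V'_a\oplus I_{\ell^2})_a$ are strongly equivalent.
\end{itemize}

For operators on $\ell^2$ and the quiver $\bullet\to\bullet$, (E) and (EE) are the relations studied in~\cite{Ti}; in this case we denote (E) by $T\sim S$. For a single loop, (E) is similarity.

Our reference for descriptive set theory is~\cite{Ke}. The Borel sets of the strong operator topology make $\LL(\ell^2)$ a standard Borel space, on which the algebraic operations and the adjoint are Borel maps. When we speak of the complexity of (E) or (EE), all the spaces $X_p$ are taken to be $\ell^2$, so that the representations of $\Gamma$ form a finite power of $\LL(\ell^2)$. The three relations above are projections of Borel sets, hence analytic.

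An equivalence relation $\mathsf E$ is \emph{Borel reducible} to $\mathsf F$ if there is a Borel map $\phi$ with $x\Eq y\Leftrightarrow\phi(x)\mathrel{\mathsf F}\phi(y)$. An analytic equivalence relation is \emph{complete analytic} if every analytic equivalence relation on a standard Borel space is Borel reducible to it~\cite{LR}. It suffices to check this for relations on the Cantor space $2^\bbN$. A complete analytic equivalence relation is not Borel.

The cases that do admit a classification come from the following result, in which $E_{|T|}$ is the spectral measure of $|T|$.

\begin{theorem}[{\cite{FW}, \cite[Theorem 5.3]{Ti}}]\label{th:one}
We have $T\sim S$ if and only if $\dim\ker T=\dim\ker S$, $\dim\ker T^*=\dim\ker S^*$, and there is $0<\delta<1$ such that
\[
\operatorname{rank}E_{|T|}([\alpha,\beta))\le\operatorname{rank}E_{|S|}([\delta\alpha,\beta/\delta))\qquad(0<\alpha<\beta),
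\]
together with the same inequalities with $T$ and $S$ interchanged.
\end{theorem}

\begin{lemma}\label{le:borel}
Strong equivalence and equivalence after extension of single operators on $\ell^2$ are Borel relations. So is similarity of operators whose square is zero.
\end{lemma}

\begin{proof}
The dimensions in Theorem~\ref{th:one} are Borel functions of the operators. Since $\delta$ may be decreased, it is enough to use rational $\alpha,\beta,\delta$. Hence $T\sim S$ is a Borel relation, and so is $T\oplus I\sim S\oplus I$.

If $T^2=0$, then $\ell^2=(\ker T)^\perp\oplus\overline{\ran T}\oplus(\ker T\cap\ker T^*)$. Let $d(T)$ be the dimension of the last summand. It is a Borel function of $T$, and it is a similarity invariant because it equals $\dim(\ker T/\overline{\ran T})$. We claim that, when $T^2=S^2=0$, we have $T\approx S$ if and only if $T\sim S$ and $d(T)=d(S)$. Necessity is clear. Conversely, let $UT=SV$ with $U,V$ invertible. A similarity is obtained by using $P_{(\ker S)^\perp}V$ on the first summand, $U$ on the second, and any unitary between the third summands.
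\end{proof}

Finally, we recall how analytic relations are described by trees. We write $x|n$ for the first $n$ terms of a sequence $x$. If $\mathsf E\subset2^\bbN\times2^\bbN$ is analytic, there is a set $\TT$ of triples $\tau=(s,t,\gamma)\in\bigcup_n2^n\times2^n\times\bbN^n$, closed under taking initial segments, such that
\begin{equation}\label{eq:tree}
x\Eq y\iff\text{there is }\beta\in\bbN^\bbN\text{ with }(x|n,y|n,\beta|n)\in\TT\text{ for all }n.
\end{equation}
Such a triple $(x,y,\beta)$ is a \emph{branch} of $\TT$, and its initial segments are said to lie on it. For a node $\tau=(s,t,\gamma)$ we put $\tau^+=s$ and $\tau^-=t$. An \emph{antichain} is a set of nodes none of which extends another. An antichain has at most one node on any given branch.

\begin{lemma}\label{le:width}
Suppose that the antichains contained in a set $\cN\subset\TT$ have bounded cardinality. Then there are finitely many branches of $\TT$ that contain all but finitely many nodes of $\cN$.
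\end{lemma}

\begin{proof}
Choose an antichain $\cA\subset\cN$ of maximal cardinality. Every node of $\cN$ is comparable with a member of $\cA$, and only finitely many nodes precede members of $\cA$. The nodes of $\cN$ extending a given $\tau\in\cA$ form a chain, since otherwise $\tau$ could be replaced by two incomparable nodes. Each of these chains is finite or lies on a branch.
\end{proof}

\section{A coding theorem}\label{se:coding}

\begin{definition}
Let $\Lambda$ be a countably infinite set. A \emph{$\Lambda$-system} $\bX=(X,(D_\lambda)_{\lambda\in\Lambda})$ consists of a Hilbert space $X$ and operators $D_\lambda\in\LL(X)$, whose norms need not be uniformly bounded. We write $\bX\simeq\bX'$ if there is an invertible $u\in\LL(X,X')$ such that
\begin{equation}\label{eq:almost}
\sup_{\lambda\in\Lambda}\|uD_\lambda-D'_\lambda u\|<\infty.
\end{equation}
\end{definition}

This is an equivalence relation; symmetry follows from the identity $u^{-1}D'-Du^{-1}=u^{-1}(D'u-uD)u^{-1}$. It is compatible with finite direct sums, which are formed separately for each $\lambda$.

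\begin{theorem}\label{th:coding}
Let $\mathsf E$ be an analytic equivalence relation on $2^\bbN$. There are a set $\Lambda$, a Hilbert space $X$, and $\Lambda$-systems $\bX_x=(X,(D^x_\lambda))$, $x\in2^\bbN$, such that:
\begin{itemize}
\item[(i)] for each $\lambda$, the operator $D_\lambda^x$ depends on only finitely many coordinates of~$x$;
\item[(ii)] $x\Eq y$ if and only if $\bX_x\simeq\bX_y$.
\end{itemize}
\end{theorem}

Fix a tree $\TT$ satisfying~\eqref{eq:tree}. For $\tau\in\TT$ and $\epsilon\in\{+,-\}$, let $R_\tau^\epsilon$ be a Hilbert space with orthonormal basis $(e^\epsilon_{\tau,k})_{k\in\bbN}$. Put
\[
R_\tau=R_\tau^+\oplus R_\tau^-,\qquad Y=\bbC\eta\oplus\bigoplus_{\tau\in\TT}R_\tau,
\]
where $\eta$ is a unit vector. A \emph{colour} is either the symbol $*$ or a pair $(\epsilon,s)$, where $s$ is a finite binary sequence. We give $\eta$ the colour $*$, and each $e^\epsilon_{\tau,k}$ the colour $(\epsilon,\tau^\epsilon)$. The system $\bY$ on $Y$ consists of three families of operators, and $\Lambda$ is the set that labels them.

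\begin{itemize}
\item[(a)] The operators $mP_c$, where $m\ge1$ is an integer, $c$ is a colour, and $P_c$ is the orthogonal projection onto the closed span of the basis vectors of colour $c$.
\item[(b)] The operators $J_{\tau,m}$ and $J_{\tau,m}^*$, for $\tau\in\TT$ and $m\ge1$. Here
\[
J_{\tau,m}e^+_{\tau,k}=\min(k,m)\,e^-_{\tau,k},
\]
and $J_{\tau,m}$ vanishes on the orthogonal complement of $R_\tau^+$.
\item[(c)] The operators $\langle\cdot,\eta\rangle f$ with $f=\sum_{\tau\in\cA}f_\tau$. Here $\cA$ is a finite antichain, and $f_\tau$ belongs to a fixed countable symmetric dense subset of the unit ball of $R_\tau$.
\end{itemize}

For $x\in2^\bbN$ and $\epsilon\in\{+,-\}$ we also define a $\Lambda$-system $\bL_x^\epsilon$ on $\ell^2$. The $n$-th basis vector $\xi_n$ receives the colour $(\epsilon,x|n)$. The operators of type (a) are defined from this colouring as before, and those of types (b) and (c) are zero. Finally, set
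\[
\bX_x=\bY\oplus\bL_x^+,\qquad X=Y\oplus\ell^2.
\]
Only the operators of type (a) depend on $x$, and the one with colour $(+,s)$, $s\in2^n$, depends only on $x|n$. This proves (i). The next two lemmas prove (ii).

\begin{lemma}\label{le:absorb}
If $x\Eq y$, then $\bY\oplus\bL_x^+\oplus\bL_y^-\simeq\bY$ and $\bX_x\simeq\bX_y$.
\end{lemma}

\begin{proof}
Choose a branch $(x,y,\beta)$, and let $\tau_n$ be its node of length $n$. Denote by $\xi_n^+$ and $\xi_n^-$ the basis vectors of $\bL_x^+$ and $\bL_y^-$. Define a unitary $u:Y\oplus\ell^2\oplus\ell^2\to Y$ by
\[
u\xi_n^\epsilon=e^\epsilon_{\tau_n,0},\qquad ue^\epsilon_{\tau_n,k}=e^\epsilon_{\tau_n,k+1},
\]
letting $u$ fix $\eta$ and all $R_\tau$ with $\tau$ off the branch.

Since $u$ preserves colours, it intertwines the operators of type (a) exactly. The same is true in type (b) when $\tau$ is off the branch. For $\tau=\tau_n$, the difference in~\eqref{eq:almost} corresponding to $J_{\tau,m}$ sends $e^+_{\tau,k}$ to
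\[
\big(\min(k,m)-\min(k+1,m)\big)e^-_{\tau,k+1}
\]
and vanishes on all other basis vectors. Its norm is therefore at most $1$, and $J^*_{\tau,m}$ is treated in the same way. In type (c) the difference is $\langle\cdot,\eta\rangle(uf-f)$. At most one node of $\cA$ lies on the branch, so its norm is at most $2$. This proves the first assertion.

Applying that assertion to the pairs $(y,x)$ and $(x,x)$, both of which belong to $\mathsf E$, we get
\[
\bY\oplus\bL_x^+\simeq\bY\oplus\bL_y^+\oplus\bL_x^-\oplus\bL_x^+\simeq\bY\oplus\bL_y^+.\qedhere
\]
\end{proof}

\begin{lemma}\label{le:index}
If $\bX_x\simeq\bX_y$, then $x\Eq y$.
\end{lemma}

\begin{proof}
Let $u\in\LL(X)$ be invertible and satisfy~\eqref{eq:almost}. Denote by $P_c^x$ and $P_c^y$ the colour projections of the two systems. Letting $m\to\infty$ in type (a) gives
\begin{equation}\label{eq:colours}
uP_c^x=P_c^yu\quad\text{for every colour }c.
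\end{equation}
In particular $u\eta$ is a nonzero multiple of $\eta$, and after rescaling $u$ we may assume that $u\eta=\eta$. Let $C$ be the supremum in~\eqref{eq:almost}.

\emph{Step 1: an index at each node.} Let $J_\tau\in\LL(X)$ be the partial isometry with initial space $R_\tau^+$ that sends $e^+_{\tau,k}$ to $e^-_{\tau,k}$. The operator $m^{-1}J_{\tau,m}-J_\tau$ has finite rank, while the commutator of $u$ with $m^{-1}J_{\tau,m}$ has norm at most $C/m$. Hence $uJ_\tau-J_\tau u$ is compact, and similarly so is $uJ_\tau^*-J_\tau^*u$. It follows that $u$ commutes modulo compact operators with $J_\tau^*J_\tau$ and $J_\tau J_\tau^*$, which are the projections onto $R_\tau^+$ and $R_\tau^-$.

Since $u$ is invertible, its compressions $u_\tau^\pm$ to $R_\tau^\pm$ are Fredholm. Moreover $J_\tau$ intertwines them modulo compact operators. We may therefore define
\[
i(\tau)=\ind u_\tau^+=\ind u_\tau^-.
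\]

\emph{Step 2: few indices are nonzero.} Put $a_\tau=\|(u-I)|R_\tau\|$. Evaluating the differences of type (c) at $\eta$ gives $\|uf-f\|\le C$ for all the vectors $f$ in (c). By averaging over signs,
\[
\sum_{\tau\in\cA}\|(u-I)f_\tau\|^2=2^{-\#\cA}\sum_{\pm}\Big\|(u-I)\sum_{\tau\in\cA}\pm f_\tau\Big\|^2\le C^2.
\]
Taking suprema over the $f_\tau$, we obtain
\begin{equation}\label{eq:antichain}
\sum_{\tau\in\cA}a_\tau^2\le C^2
\end{equation}
for every finite antichain $\cA$, and hence for every antichain. If $a_\tau<1$, then $u_\tau^+$ is invertible and $i(\tau)=0$. Thus each antichain in
\[
\cN=\{\tau\in\TT:i(\tau)\ne0\}
\]
has at most $C^2$ elements.

\emph{Step 3: a conservation law.} Fix a colour $c=(\epsilon,s)$ with $s\in2^n$. Let $\TT_c=\{\tau\in\TT:\tau^\epsilon=s\}$ and $Y_c=\bigoplus_{\tau\in\TT_c}R_\tau^\epsilon$. We compute the index of the compression $u_c$ of $u$ to $Y_c$ in two ways.

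The set $\TT_c$ is an antichain, so by~\eqref{eq:antichain} it has a finite subset $F$ with $\sum_{\tau\in\TT_c\setminus F}a_\tau^2<1$. By the Cauchy--Schwarz inequality, $u-I$ has norm less than $1$ on $Y_c'=\bigoplus_{\tau\in\TT_c\setminus F}R_\tau^\epsilon$. So the compression of $u$ to $Y_c'$ is invertible, and $i(\tau)=0$ for $\tau\in\TT_c\setminus F$. By Step 1, $u_c$ is a compact perturbation of the direct sum of this compression and the operators $u_\tau^\epsilon$, $\tau\in F$. Hence $\ind u_c=\sum_{\tau\in\TT_c}i(\tau)$, with only finitely many nonzero terms.

On the other hand, by~\eqref{eq:colours}, $u_c$ is the composition of the inclusion $Y_c\to P_c^xX$, the invertible operator $u:P_c^xX\to P_c^yX$, and the projection $P_c^yX\to Y_c$. Therefore
\[
\ind u_c=\dim(P_c^yX\ominus Y_c)-\dim(P_c^xX\ominus Y_c).
\]
Write $[\,\cdot\,]$ for the value $1$ or $0$ according as a statement is true or false. We have shown that, for every $n$ and every $s\in2^n$,
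\begin{equation}\label{eq:flow}
\sum_{\tau^+=s}i(\tau)=[s=y|n]-[s=x|n],\qquad\sum_{\tau^-=s}i(\tau)=0.
\end{equation}

\emph{Step 4: conclusion.} By Step 2 and Lemma~\ref{le:width}, all sufficiently long nodes of $\cN$ lie on finitely many branches $(x_l,y_l,\beta_l)$, $1\le l\le r$. By~\eqref{eq:tree}, $x_l\Eq y_l$ for each $l$. Let $\mathcal P=\{x,y,x_1,y_1,\dots,x_r,y_r\}$. Choose $n$ so large that all nodes of $\cN$ of length $n$ lie on these branches and $z\mapsto z|n$ is injective on $\mathcal P$. Put
\[
\Sigma=\{z|n:z\in\mathcal P,\ z\Eq x\}.
\]
For $z\in\mathcal P$ we have $z|n\in\Sigma$ if and only if $z\Eq x$. Consequently, for $\tau\in\cN$ of length $n$, the conditions $\tau^+\in\Sigma$ and $\tau^-\in\Sigma$ are equivalent. Summing~\eqref{eq:flow} over $s\in\Sigma$ gives
\[
[y\Eq x]-1=\sum_{\tau^+\in\Sigma}i(\tau)=\sum_{\tau^-\in\Sigma}i(\tau)=0.
\]
Thus $y\Eq x$.
\end{proof}

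\section{From systems to weighted shifts}\label{se:shifts}

We identify $\Lambda$ with $\{1,2,\dots\}$, fix positive numbers $M_j$, and consider in this section only systems with $\|D_j\|\le M_j$ for all $j$.

\begin{lemma}\label{le:shift}
To each such system $\bX$ one can associate an operator $T(\bX)$ on $\ell^2(\bbN;X\oplus X)$ with the following properties.
\begin{itemize}
\item[(i)] $T(\bX)\approx T(\bX')$ if and only if $\bX\simeq\bX'$.
\item[(ii)] $T(\bX\oplus\bX')$ is unitarily equivalent to $T(\bX)\oplus T(\bX')$.
\item[(iii)] If $X=X'$ and $D_l=D'_l$ for $l\le j$, then $\|T(\bX)-T(\bX')\|\le2/j$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix integers $n_j\ge jM_j$. We construct a sequence $F_0=0,F_1,F_2,\dots$ in $\LL(X)$ by stages. At stage $j$ the sequence moves from $0$ to $D_j$ in $n_j$ equal steps and returns to $0$ in the same way. It then moves from $0$ to $jI$ in $j^2$ equal steps and returns likewise. Each step in stage $j$ has norm at most $1/j$. The pattern is the same for all systems, so for every $u\in\LL(X,X')$,
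\begin{equation}\label{eq:same}
\sup_k\|uF_k-F'_ku\|=\sup_j\|uD_j-D'_ju\|.
\end{equation}
Put
\[
G_k=\begin{pmatrix}I&F_k\\0&I\end{pmatrix},\qquad
W_k=G_{k+1}G_k^{-1}=\begin{pmatrix}I&F_{k+1}-F_k\\0&I\end{pmatrix},
\]
so that $\|W_k^{\pm1}\|\le2$, and define
\[
T(\bX)(v_0,v_1,\dots)=(0,W_0v_0,W_1v_1,\dots).
\]
Properties (ii) and (iii) are immediate. To prove (i), write $T=T(\bX)$ and $T'=T(\bX')$.

If $u$ is invertible and satisfies~\eqref{eq:almost}, then by~\eqref{eq:same} the operators
\[
G'_k(u\oplus u)G_k^{-1}=\begin{pmatrix}u&F'_ku-uF_k\\0&u\end{pmatrix}
\]
and their inverses are uniformly bounded. Their direct sum is a similarity between $T$ and $T'$.

Conversely, let $UT=T'U$ with $U$ invertible. The range of $T^k$ consists of the sequences whose first $k$ entries vanish, and the same holds for $T'$. Hence $U$ and $U^{-1}$ have lower triangular block matrices, and their diagonal entries are mutually inverse. Comparing the entries in position $(k+1,k)$ gives $U_{k+1,k+1}W_k=W'_kU_{kk}$, whence $U_{kk}=G'_kU_{00}G_k^{-1}$. These operators have norm at most $\|U\|$.

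Write $U_{00}=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. For an index $k$ with $F_k=jI$ and $F'_k=jI$, the upper right entry of $U_{kk}$ is $b+j(d-a)-j^2c$. Since $j$ is arbitrary, $c=0$ and $d=a$. The same argument shows that $U_{00}^{-1}$ has this form too, so $a$ is invertible. For general $k$ the upper right entry of $U_{kk}$ is now $b+F'_ka-aF_k$. By~\eqref{eq:same}, the operator $a$ satisfies~\eqref{eq:almost}.
\end{proof}

\section{Diagrams with two arrows}\label{se:two}

Let $H$ be a Hilbert space and $K=\ell^2(\bbN;H)$. We denote by $e_kh$ the sequence whose only nonzero entry is $h$, in position $k$. Put $\rho_k=2^{-k^2}$ and define $B\in\LL(K)$ by $Be_kh=\rho_k^2e_kh$. For $T\in\LL(H)$, $i\in\bbN$, $h\in H$ and $v\in K$, set
\begin{align*}
g_i^T(h)&=e_{2i}h+e_{2i+1}h+e_{2i+2}h+e_{2i+4}Th,\\
(\Phi_Tv)_i&=v_{2i}-v_{2i-1}-v_{2i+1}-Tv_{2i-3},
\end{align*}
where $v_k=0$ for $k<0$. Then $\Phi_T\in\LL(K)$ and $\Phi_Tg_i^T(h)=0$. Define
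\[
A_Te_ih=\rho_{2i+4}B^{-1/2}g_i^T(h),\qquad\Psi_T=\Phi_TB^{1/2}.
\]
Since $(\rho_k)$ decreases, $A_T$ extends to an operator on $K$ of norm at most $3+\|T\|$. Looking at the odd entries shows that $A_T$ is injective. We have $\Psi_TA_T=0$, and both $A_T$ and $\Psi_T$ are norm continuous functions of $T$.

If $tT=T't$ with $t$ invertible, then $\hat t=t\oplus t\oplus\cdots$ satisfies
\begin{equation}\label{eq:easy}
\hat tB=B\hat t,\qquad\hat tA_T=A_{T'}\hat t,\qquad\hat t\,\Psi_T=\Psi_{T'}\hat t.
\end{equation}
The next lemma is a converse that allows for an extension space.

\begin{lemma}\label{le:two}
Let $T,T'\in\LL(H)$, and let $Z$ be a Hilbert space, possibly zero. Suppose that $u,d$ are invertible operators on $K\oplus Z$ such that $(B\oplus I)u=d(B\oplus I)$ and
\begin{equation}\label{eq:hyp}
(\Psi_{T'}\oplus0)\,u\,(A_T\oplus0)=0,\qquad(\Psi_T\oplus0)\,u^{-1}(A_{T'}\oplus0)=0.
\end{equation}
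Then $T\approx T'$.
\end{lemma}

\begin{proof}
Write $K\oplus Z=\bigoplus_kK_k$, where $K_0=H\oplus Z$ and $K_k=H$ for $k\ge1$. Since $\rho_0=1$, the operator $B\oplus I$ acts on $K_k$ as the scalar $\rho_k^2$. Let $C$ bound the norms of $u^{\pm1}$ and $d^{\pm1}$. The block entries of $u$ and $d$ satisfy
\[
\tilde u_{jk}:=\frac{\rho_j}{\rho_k}u_{jk}=\frac{\rho_k}{\rho_j}d_{jk}.
\]
One of the two ratios equals $2^{-|j^2-k^2|}$, and therefore
\begin{equation}\label{eq:off}
\|\tilde u_{jk}\|\le C2^{-j-k}\qquad(j\ne k).
\end{equation}
Thus $(\tilde u_{jk})$ is the matrix of a bounded operator $\tilde u=\Delta+\Omega$, where $\Delta$ is diagonal with entries $u_k:=u_{kk}$, and $\|\Omega|K_k\|\le2C2^{-k}$. Moreover $\tilde u(B^{1/2}\oplus I)=(B^{1/2}\oplus I)u$.

The first relation in~\eqref{eq:hyp} now says that $(\Phi_{T'}\oplus0)\tilde ug_i^T(h)=0$. For $i\ge1$ it follows that
\[
\|\Phi_{T'}\Delta g_i^T(h)\|=\|(\Phi_{T'}\oplus0)\Omega g_i^T(h)\|\le C'4^{-i}\|h\|,
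\]
with $C'$ independent of $i$ and $h$. The entries of $\Phi_{T'}\Delta g_i^T(h)$ in positions $i$, $i+1$ and $i+2$ are
\[
(u_{2i}-u_{2i+1})h,\qquad(u_{2i+2}-u_{2i+1})h,\qquad(u_{2i+4}T-T'u_{2i+1})h.
\]
The first two show that $u_k$ converges in norm to some $t\in\LL(H)$, and the third gives $tT=T't$.

The same argument applies to $v=u^{-1}$, whose diagonal entries $v_k$ therefore converge in norm to some $t'$. By~\eqref{eq:off} and its analogue for $v$,
\[
\|I-u_kv_k\|=\Big\|\sum_{j\ne k}u_{kj}v_{jk}\Big\|=\Big\|\sum_{j\ne k}\tilde u_{kj}\tilde v_{jk}\Big\|\le2C^24^{-k}.
\]
Hence $tt'=I$, and in the same way $t't=I$.
\end{proof}

\begin{corollary}\label{co:A3}
Consider any one of the three representations
\[
K\xrightarrow{A_T}K\xrightarrow{B}K,\qquad
K\xleftarrow{\Psi_T}K\xrightarrow{B}K,\qquad
K\xrightarrow{\Psi_T^*}K\xleftarrow{B}K.
\]
If $T\approx T'$, the representations associated with $T$ and $T'$ are strongly equivalent. If they are equivalent after extension, then $T\approx T'$.
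\end{corollary}

\begin{proof}
Taking adjoints, and replacing each $U_p$ by $(U_p^*)^{-1}$, reduces the third case to the second. In the first two cases the first assertion is~\eqref{eq:easy}.

For the second assertion, let $w,u,d$ be the invertible operators on $K\oplus\ell^2$ at the three vertices, from left to right. Then $(B\oplus I)u=d(B\oplus I)$, and
\[
u(A_T\oplus I)=(A_{T'}\oplus I)w\qquad\text{or}\qquad(\Psi_{T'}\oplus I)u=w(\Psi_T\oplus I),
\]
according to the case. Since $\Psi_TA_T=\Psi_{T'}A_{T'}=0$, either identity implies both relations~\eqref{eq:hyp}. Lemma~\ref{le:two} applies.
\end{proof}

\begin{corollary}\label{co:nilpotent}
Define $N(T)$ on $K\oplus K\oplus K$ by
\[
N(T)(v_1,v_2,v_3)=(0,A_Tv_1,Bv_2).
\]
Then $N(T)^3=0$, and $N(T)\approx N(T')$ if and only if $T\approx T'$. The map $T\mapsto N(T)$ is norm continuous and preserves finite direct sums up to unitary equivalence.
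\end{corollary}

\begin{proof}
Only the implication $N(T)\approx N(T')\Rightarrow T\approx T'$ needs proof. Since $A_T$ and $B$ are injective, $\ker N(T)=0\oplus0\oplus K$ and $\ker N(T)^2=0\oplus K\oplus K$. So a similarity $U$ between $N(T)$ and $N(T')$ is lower triangular, as is its inverse, and its diagonal entries are invertible. They satisfy $U_{22}A_T=A_{T'}U_{11}$ and $U_{33}B=BU_{22}$. Now apply the first case of Corollary~\ref{co:A3}.
\end{proof}

\section{Similarity and equivalence after extension}\label{se:main}

\begin{theorem}\label{th:main}
For every analytic equivalence relation $\mathsf E$ on $2^\bbN$ there is a norm continuous map $x\mapsto N_x$ from $2^\bbN$ to $\LL(\ell^2)$ such that $N_x^3=0$ and
\[
x\Eq y\iff N_x\approx N_y.
\]
Consequently, similarity is a complete analytic equivalence relation, both on $\LL(\ell^2)$ and on the set of operators whose cube is zero.
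\end{theorem}

\begin{proof}
Take the systems $\bX_x$ of Theorem~\ref{th:coding}. By part (i) of that theorem, $\sup_x\|D_j^x\|<\infty$ for each $j$, so Lemma~\ref{le:shift} applies to all of them with the same numbers $M_j$. Together with Lemma~\ref{le:shift}(iii), the same property shows that $x\mapsto T(\bX_x)$ is norm continuous. Put $N_x=N(T(\bX_x))$, and identify the underlying space, which does not depend on $x$, with $\ell^2$. By Theorem~\ref{th:coding}, Lemma~\ref{le:shift} and Corollary~\ref{co:nilpotent},
\[
x\Eq y\iff\bX_x\simeq\bX_y\iff T(\bX_x)\approx T(\bX_y)\iff N_x\approx N_y.\qedhere
\]
\end{proof}

By Lemma~\ref{le:borel}, the cube cannot be replaced by the square. Since isomorphism of separable Banach spaces is complete analytic~\cite{FLR}, it is Borel bireducible with similarity. The difficulty persists when one of the two operators is fixed.

\begin{corollary}
There is an operator $N\in\LL(\ell^2)$ with $N^3=0$ whose similarity orbit is not a Borel set, even for the norm topology.
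\end{corollary}

\begin{proof}
Let $P\subset2^\bbN$ be analytic and not Borel. Declare $x\Eq y$ if $x=y$ or $x,y\in P$. For $p\in P$, the preimage of the orbit of $N_p$ under the norm continuous map $x\mapsto N_x$ is $P$.
\end{proof}

We can now determine how far the classification in~\cite{Ti} extends.

\begin{theorem}\label{th:dichotomy}
Let $\Gamma$ be a connected quiver with at least one arrow.
\begin{itemize}
\item[(i)] If $\Gamma$ consists of one arrow between two distinct vertices, then strong equivalence and equivalence after extension of its representations are Borel.
\item[(ii)] In every other case, both relations are complete analytic.
\end{itemize}
\end{theorem}

\begin{proof}
Part (i) is contained in Lemma~\ref{le:borel}. For (ii), fix $\mathsf E$ and $N_x$ as in Theorem~\ref{th:main}. We construct a continuous map $x\mapsto V_x$ such that $V_x$ and $V_y$ are strongly equivalent if $x\Eq y$, and are not equivalent after extension otherwise. It is enough to do this for a subquiver. Indeed, the remaining arrows can be represented by zero. Strong equivalences then extend from the subquiver to $\Gamma$, while equivalences after extension restrict to the subquiver.

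If $\Gamma$ has a loop, represent it by $N_x$. A similarity between $N_x\oplus I$ and $N_y\oplus I$ restricts to a similarity between $N_x$ and $N_y$, because it maps the kernel of the cube of the first operator onto that of the second.

Otherwise $\Gamma$ has two arrows with a common endpoint, neither of which is a loop. If they have both endpoints in common, represent one by $I$ and the other by $N_x$. The identity arrow forces the intertwining operators at the two vertices to coincide, and we are back in the case of a loop. If they have only one endpoint in common, they form one of the three quivers in Corollary~\ref{co:A3}, and we apply that corollary with $T=N_x$.
\end{proof}

Two triples of closed subspaces are called \emph{isomorphic} if an invertible operator carries one onto the other, term by term. In finite dimensions there are just nine indecomposable triples (see~\cite{EW2}), and in infinite dimensions the isomorphism problem for pairs is governed by operator ranges~\cite{EW3}. We identify a subspace with its orthogonal projection.

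\begin{corollary}
Isomorphism of triples of closed subspaces of $\ell^2$ is a complete analytic equivalence relation.
\end{corollary}

\begin{proof}
The relation is analytic. For $T\in\LL(H)$ consider the following subspaces of $K\oplus K$:
\[
M_1=K\oplus0,\qquad M_2=\{(v,Bv):v\in K\},\qquad M_3^T=\{(v,Bv):\Psi_Tv=0\}.
\]
The last one is the kernel of an operator depending continuously on $T$, so its projection is a Borel function of $T$. If $T\approx T'$, then by~\eqref{eq:easy} the operator $\hat t\oplus\hat t$ is an isomorphism of the two triples.

Conversely, let $W$ be an isomorphism. Since $WM_2=M_2$, we have $W(v,Bv)=(uv,Buv)$ for an invertible $u$, and $u\ker\Psi_T=\ker\Psi_{T'}$. Since $WM_1=M_1$, the operator $W$ induces an invertible $d$ on the second coordinate, and $dB=Bu$. As $\ran A_T\subset\ker\Psi_T$, and likewise for $T'$, Lemma~\ref{le:two} with $Z=0$ gives $T\approx T'$. Theorem~\ref{th:main} completes the proof.
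\end{proof}

We turn to operator functions. Let $F,G$ be holomorphic $\LL(\ell^2)$-valued functions on an open set $\mathcal U$. They are \emph{equivalent after extension} on $\mathcal U$ if $U(F\oplus I)=(G\oplus I)V$ for holomorphic functions $U,V$ with invertible values. They are \emph{Schur coupled} on $\mathcal U$ if $F=A-BD^{-1}C$ and $G=D-CA^{-1}B$ for holomorphic functions $A,B,C,D$, where $A$ and $D$ have invertible values. Both relations are already as complicated as possible near a single point at which the inverses have a pole of order three.

\begin{corollary}
Let $\mathsf E$ and $N_x$ be as in Theorem~\ref{th:main}, and let $\mathcal U$ be an open disc centred at $0$. The following are equivalent:
\begin{itemize}
\item[(i)] $x\Eq y$.
\item[(ii)] $zI-N_x$ and $zI-N_y$ are Schur coupled on $\mathcal U$.
\item[(iii)] $zI-N_x$ and $zI-N_y$ are equivalent after extension on $\mathcal U$.
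\end{itemize}
\end{corollary}

\begin{proof}
Denote the two functions by $F$ and $G$. If (i) holds, then $G=tFt^{-1}$ for a constant $t$, and (ii) holds with $A=D=I$, $B=(I-F)t^{-1}$ and $C=t$. If (ii) holds, block Gaussian elimination in $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ yields both $F\oplus D$ and $A\oplus G$, which gives (iii).

That (iii) implies $N_x\approx N_y$ is known~\cite{GKL,KMR}; we recall the argument. Let $\mathcal O$ be the space of holomorphic functions $(f,g):\mathcal U\to\ell^2\oplus\ell^2$. Put $\pi_x(f,g)=f_0+N_xf_1+N_x^2f_2$, where the $f_k$ are the Taylor coefficients of $f$ at $0$. The map $\pi_x$ is onto $\ell^2$ and transforms multiplication by $z$ into $N_x$. The principal part of $F^{-1}f$ at $0$ is $F^{-1}\pi_x(f,g)$, so $\ker\pi_x=(F\oplus I)\mathcal O$. Define $\pi_y$ in the same way. Multiplication by $U$ is a bijection of $\mathcal O$ that carries $\ker\pi_x$ onto $\ker\pi_y$. It thus induces a linear bijection $t$ of $\ell^2$ with $tN_x=N_yt$. Finally, $t$ is bounded, since $th=\pi_y(U(\cdot)(h,0))$.
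\end{proof}

\section{Kaplansky's test problems}\label{se:kaplansky}

The classification of one operator in~\cite{Ti} rests on a Cantor--Bernstein argument. No such principle holds for similarity. Kaplansky's first test problem~\cite{Ka} asks whether two objects must be isomorphic when each is isomorphic to a direct summand of the other. The second asks whether they must be isomorphic when their doubles are. We write $N^{(k)}$ for the direct sum of $k$ copies of $N$, and use the same notation for systems.

\begin{theorem}\label{th:kaplansky}
For every $n\ge2$ there are $N,N'\in\LL(\ell^2)$ with $N^3=N'^3=0$ such that each is similar to a direct summand of the other, and
\[
N^{(k)}\approx N'^{(k)}\iff n\text{ divides }k.
\]
\end{theorem}

\begin{proof}
Let $\theta_m$ be the diagonal operator on $\ell^2$ with entries $\min(l,m)$, $l\in\bbN$, and let $\varepsilon_{pq}$ be the matrix units of $\LL(\bbC^n)$. In this proof $\bY$ denotes the system on $Y=\ell^2\otimes\bbC^n$ formed by all the operators $\theta_m\otimes\varepsilon_{pq}$. Let $\bO$ be the system of zero operators on $\bbC$, and put $\bY'=\bY\oplus\bO$.

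Shifting each of the $n$ copies of $\ell^2$ by one place, as in Lemma~\ref{le:absorb}, shows that $\bY\oplus\bO^{(n)}\simeq\bY$. Hence each of $\bY,\bY'$ is isomorphic to a direct summand of the other, and $\bY'^{(k)}\simeq\bY^{(k)}$ when $n$ divides $k$.

Conversely, let $u:Y^k\oplus\bbC^k\to Y^k$ implement $\bY'^{(k)}\simeq\bY^{(k)}$. Its restriction $u_0$ to $Y^k=(\ell^2)^k\otimes\bbC^n$ is Fredholm of index $-k$. Since $m^{-1}\theta_m-I$ has finite rank, $u_0$ commutes modulo compact operators with every $I\otimes\varepsilon_{pq}$, as in Step 1 of Lemma~\ref{le:index}. Thus $u_0$ is a compact perturbation of an operator of the form $a\otimes I_n$. Then $a$ is Fredholm and $-k=n\ind a$, so $n$ divides $k$.

All finite direct sums of copies of $\bY$ and $\bO$ obey the same norm bounds. By Lemma~\ref{le:shift} and Corollary~\ref{co:nilpotent}, the operators $N=N(T(\bY))$ and $N'=N(T(\bY'))$ have the required properties.
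\end{proof}

\section{Final remarks}

The operators in Theorem~\ref{th:main} are far from compact, and some feature of this kind is needed. On the set of compact operators with dense range, similarity is an $F_\sigma$ relation for the norm topology.

To see this, suppose that $T_n\to T$ and $S_n\to S$ in this set, and that $u_nT_n=S_nu_n$ with $\|u_n^{\pm1}\|\le C$. After passing to a subsequence, $u_n\to u$ and $u_n^{-1}\to v$ weakly. Since $S$ is compact, $u_nTh=Su_nh+o(1)$ converges in norm for every $h$. As $T$ has dense range, $u_n\to u$ strongly. In the same way $u_n^{-1}\to v$ strongly. Hence $v=u^{-1}$ and $uT=Su$, so similarity with a given bound $C$ is a closed condition.

In the construction of Section~\ref{se:coding} it is this passage to the limit that fails. An infinitely branching tree may contain arbitrarily long finite approximations to a pair $(x,y)$ without containing a branch above it.

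\end{document}
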